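\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\usepackage{mathrsfs}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thm*}{Theorem}
\newtheorem*{ntt}{Notation}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\varepsilon}
\newcommand{\la}{\lambda}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Operators from subspaces to quotients]{All operators from subspaces to quotients can be scalar plus compact}
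\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46B03, 46B06, 46B20, 46B28, 46B70}
\keywords{Scalar-plus-compact property, spreading models, saturation under constraints, uniform convexity, complex interpolation}

\begin{abstract}
A uniformly convex Banach space $X$ with a basis is constructed, over either scalar field, so that every bounded operator from a subspace of $X$ into a quotient of $X$ is a scalar multiple of the canonical map plus a compact operator. In particular, every quotient of every subspace of $X$ or of $X^*$ has the scalar-plus-compact property. Thus the question of Gowers and Schlumprecht, whether non-trivial operators can always be found on a subspace, has a negative answer even if passing to quotients and duals is also allowed. For any given $p>2$, both $X$ and $X^*$ can be made as uniformly convex as $L_p$.
\end{abstract}

\maketitle

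\section{Introduction}

Much of the structure theory of Banach spaces asks what can be gained by replacing a space with one of its subspaces or quotients. The examples of B. Tsirelson \cite{T} and of W.T. Gowers and B. Maurey \cite{GM} show that a subspace need not provide a copy of $c_0$ or $\ell_r$, or even an unconditional basis. Some structure is nevertheless always present. Every infinite dimensional space has spreading models, and by the theorem of J-L. Krivine \cite{K} each of them has some $\ell_r$ finitely block represented. K. Beanland, D. Freeman and P. Motakis \cite{BFM} used saturation under constraints to prescribe this remaining structure in all subspaces at once. They thereby answered several questions of G. Androulakis, E. Odell, Th. Schlumprecht and N. Tomczak-Jaegermann \cite{AOST}, one of whose aims had been to use spreading models and Krivine's theorem to produce operators. That aim is the subject of this paper.

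Every Banach space carries the operators $\la I+K$ with $K$ compact. S.A. Argyros and R. Haydon \cite{AH} constructed a non-reflexive space which carries no others. Following Gowers \cite{G}, Schlumprecht \cite{S} asked whether every infinite dimensional space $X$ has a subspace $Y$ and an operator $Y\to X$ that is not a compact perturbation of a multiple of the inclusion. Gowers had proved this for the space of \cite{GM}. By \cite{AOST} it holds whenever a weakly null sequence has a spreading model which is not equivalent to the basis of $\ell_1$ but has $1$ in its Krivine set. Further sufficient conditions, which compare the growth of different spreading models, are given in \cite{S} and \cite{AS}. In the other direction, Argyros and Motakis \cite{AM} built a reflexive space in which every operator on a subspace is a scalar plus an operator with compact cube.

Quotients are a second possible source of operators, and rigidity of the subspaces does not control them. V. Ferenczi \cite{F2} proved that every quotient of a subspace of the Gowers--Maurey space is indecomposable, but he also showed that hereditary indecomposability does not pass to quotients or duals in general. The strongest rigidity one can ask for in this setting is that the canonical map be, modulo compact operators and scalars, the only operator from any subspace to any quotient. We prove that this is possible.

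\begin{thm*}
Let $2<p<\infty$ and let $\K$ be $\R$ or $\C$. There exists an infinite dimensional Banach space $X$ over $\K$, with a bimonotone basis, such that:
\begin{itemize}
\item[(i)] If $Y$ and $Z$ are closed subspaces of $X$ and $q:X\to X/Z$ is the quotient map, then every bounded operator $T:Y\to X/Z$ has the form $T=\la q|_Y+K$ with $\la\in\K$ and $K$ compact. The same is true of $X^*$.
\item[(ii)] On every quotient of a subspace of $X$ or of $X^*$, every bounded operator is a scalar multiple of the identity plus a compact operator.
\item[(iii)] Both $X$ and $X^*$ are uniformly convex, with modulus of convexity at least $1-(1-(\ee/2)^p)^{1/p}$.
\end{itemize}
\end{thm*}

The case $Z=\{0\}$ answers the question of Gowers and Schlumprecht negatively. The full statement says that no combination of passing to subspaces, quotients and duals produces a non-trivial operator. It also says, for example, that every operator $Y\to X/Y$ is compact. In the complex case, Lomonosov's theorem \cite{L} shows that every non-scalar operator on an infinite dimensional quotient of a subspace of $X$ has a non-trivial closed hyperinvariant subspace. The modulus in (iii) is that of $L_p$, so these phenomena occur with type and cotype arbitrarily close to $2$.

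The theorem is deduced from a statement about pairs of sequences, Proposition \ref{key}. Suppose that $(x_n)$ and $(f_n)$ are block sequences in the unit balls of $X$ and $X^*$, supported on the same intervals, and that $f_n(x_n)\to0$. Then for every power of two $d$ there are coefficients $(a_n)$ with
\[
\sum_n a_n^2=d,\qquad \Big\|\sum_n a_nx_n\Big\|\le Cd^{1/2},\qquad \Big\|\sum_n a_nf_n\Big\|\le Cd^{1/p}.
\]
As $1/2+1/p<1$, no bounded bilinear form can pair $x_n$ with $f_n$. The difficulty is that both sequences are given in advance and the coefficients must be the same. In particular we cannot pick the functionals from a convenient norming set, because they have to annihilate $Z$. We must therefore control the averages of all block sequences in $X$ and in $X^*$, with matching estimates. A by-product is that all weakly null spreading models of all quotients of $X$ grow at the same rate $\sqrt N$ (Corollary \ref{sm}). This is the opposite of the hereditary diversity obtained in \cite{BFM}.

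As a guide to the construction, consider the simplified implicit formulas
\[
\|x\|_{>s}=\Big(\|x\|_{\ell_p}^p+\sum_{k>s}\|x\|_k^p\Big)^{1/p},\qquad
\|x\|_k=\frac{c}{2^{k/2}}\sup\sum_{l=1}^{2^k}\|E_lx\|_{>\max E_{l-1}},
\]
where $E_1<E_2<\cdots$ are intervals, $\max E_0=0$, and the norm is $\|\cdot\|_{>0}$. We call $k$ the level. The thresholds $\max E_{l-1}$ are the constraints. Since $p>2$, the very high levels hardly see a normalized $\ell_2$-average of $2^j$ far apart vectors. Since all dyadic lengths are used, such averaging essentially translates the remaining levels by $j$, and it does so for functionals as well as for vectors. Hence the averages of any given pair of sequences are concentrated on levels comparable to $j$, and $j$ can be used for coding. The actual norm, defined in Section \ref{def}, adds coded functionals and is made uniformly convex by interpolation.

Several ingredients come from earlier work. Saturation under constraints is due to Odell and Schlumprecht \cite{OS1}, \cite{OS2}, and our thresholds are a form of the very fast growing condition of \cite{ABM}, \cite{AM} and \cite{BFM}. Coding by the length of an average goes back to Maurey and H. Rosenthal \cite{MR} and to \cite{GM}. Interpolating a family of spaces whose special functionals are analytic functions is the idea of Ferenczi \cite{F1}. Diagonal subspaces were used to obtain hereditarily indecomposable spaces in \cite{AF}. What we add is the system of levels that gives the two-sided estimates of Section \ref{averages}, together with a labelling of the coordinates that lets the constraints survive interpolation.

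Section \ref{prelim} collects what we need about interpolation, and Section \ref{def} defines $X$. Section \ref{basic} contains the basic estimates. In Section \ref{averages} we study averages in $X$ and in $X^*$, and in Section \ref{special} we combine them along a special sequence. The theorem is proved in Section \ref{operators}.

\section{Preliminaries}\label{prelim}

Subspaces are closed, and operators are bounded and linear. Intervals of $\N=\{1,2,\ldots\}$ are finite and nonempty unless we say otherwise, and $E<F$ means $\max E<\min F$. We write $Ex$ for the restriction of a vector or a functional $x$ to $E$. We call $(x_n)$ a \emph{block sequence on} $(E_n)$ if $E_1<E_2<\cdots$ and $x_n=E_nx_n$ for all $n$.

A statement holds for \emph{almost all} $N$-tuples $n_1<\cdots<n_N$ if it holds whenever $n_1$ is large enough, $n_2$ is large enough in terms of $n_1$, and so on. This notion is preserved by finite conjunctions and by passing to subsequences.

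Fix $2<p<\infty$, with conjugate exponent $p'$, and put
\[
\theta=1-\frac2p,\qquad \delta=\frac\theta2=\frac12-\frac1p .
\]
Constants $C_0,C_1,\ldots$ depend only on $p$. Let $\T_1$ be the arc of the unit circle centered at $1$ which has normalized measure $\theta$, and let $\T_0$ be its complement. We denote the averages over these arcs by $\E_1$ and $\E_0$.

Let $\Delta$ be a finite set. A \emph{family} on $\C^\Delta$ is a collection of norms $\nu=(\nu_t)_{t\in\T_1}$, uniformly equivalent to the Euclidean norm, such that $t\mapsto\nu_t(z)$ is measurable for each $z$. We always set $\nu_t=\|\cdot\|_{\ell_2}$ for $t\in\T_0$. The \emph{interpolated norm} is
\[
\hat\nu(z)=\inf\Big\{\esssup_{|t|=1}\nu_t(Z(t)):\ Z\in H^\infty(\C^\Delta),\ Z(0)=z\Big\}.
\]
Functionals act by the bilinear pairing $h(z)=\sum_\gamma h_\gamma z_\gamma$, and $\nu^*$ is the family of dual norms. We use the following theorem of Coifman, Cwikel, Rochberg, Sagher and Weiss \cite{C1}, \cite{C2}; see also \cite{P}.

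\begin{thm}\label{ccrsw}
For every family $\nu$, the function $\hat\nu$ is a norm and the infimum defining it is attained. The dual norm of $\hat\nu$ is the interpolated norm of $\nu^*$. For every $Z\in H^\infty(\C^\Delta)$, the number $\log\hat\nu(Z(0))$ is at most the mean of $\log\nu_t(Z(t))$ over the circle.
\end{thm}

A function attaining the infimum is called \emph{extremal} for $z$. By Jensen's inequality, every $Z\in H^\infty(\C^\Delta)$ satisfies
\begin{equation}\label{jensen}
\hat\nu(Z(0))\le\big(\E_0\|Z(t)\|_{\ell_2}^2\big)^{1/p}\big(\E_1\nu_t(Z(t))\big)^{\theta}.
\end{equation}
The next lemma lists standard consequences. Part (iv) is the argument of \cite{CR}.

\begin{lem}\label{interp}
Let $\nu,\nu'$ be families on $\C^\Delta$. Let $\Pi_1,\ldots,\Pi_N$ be the coordinate projections onto disjoint sets $\Delta_1,\ldots,\Delta_N$, and assume that they are contractive for every $\nu_t$.
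\begin{itemize}
\item[(i)] A vector or functional supported on $\Delta_a$ has an extremal function supported on $\Delta_a$. Moreover $\sum_a\hat\nu(\Pi_az)^p\le\hat\nu(z)^p$ for all $z$.
\item[(ii)] Suppose that $\nu'_t(\sum_ay_a)\le K\max_a\nu_t(y_a)$ for $t\in\T_1$ and all $y_a$ supported on $\Delta_a$. Then $\hat\nu'(\sum_ay_a)\le K^\theta(\sum_a\hat\nu(y_a)^p)^{1/p}$ for all such $y_a$.
\item[(iii)] Suppose that $\sum_a\nu_t(\Pi_az)\le\nu'_t(z)$ for $t\in\T_1$ and all $z$. Then $\sum_a\hat\nu(\Pi_az)\le N^{1/p}\hat\nu'(z)$ for all $z$.
\item[(iv)] If $\hat\nu(y),\hat\nu(z)\le1$, then $\hat\nu(\frac{y+z}2)^p+\hat\nu(\frac{y-z}2)^p\le1$.
\end{itemize}
\end{lem}

\begin{proof}
(i) For the first assertion apply $\Pi_a$ to an extremal function. If $\hat\nu(z)=1$ and $Z$ is extremal for $z$, then \eqref{jensen} gives $\hat\nu(\Pi_az)^p\le\E_0\|\Pi_aZ\|_{\ell_2}^2$. Now sum over $a$.

(ii) We may assume that $c_a=\hat\nu(y_a)>0$. Let $Y_a$ be extremal for $y_a$ and supported on $\Delta_a$. Let $u_a$ be the outer function with $u_a(0)=1$ whose modulus is $c_a^{-1}$ on $\T_1$ and $c_a^{\theta/(1-\theta)}$ on $\T_0$. Then $Z=\sum_au_aY_a$ satisfies $\nu'_t(Z(t))\le K$ on $\T_1$ and $\|Z(t)\|_{\ell_2}^2\le\sum_ac_a^p$ on $\T_0$. Apply \eqref{jensen}.

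(iii) Let $\hat\nu'(z)=1$ and let $Z$ be extremal for $z$ with respect to $\nu'$. The numbers $\alpha_a=\E_0\|\Pi_aZ\|_{\ell_2}^2$ and $\beta_a=\E_1\nu_t(\Pi_aZ(t))$ each have sum at most $1$. By \eqref{jensen} and H\"older's inequality, with $1/p+\theta+1/p=1$, we get $\sum_a\hat\nu(\Pi_az)\le\sum_a\alpha_a^{1/p}\beta_a^\theta\le N^{1/p}$.

(iv) Let $Y,Z$ be extremal for $y,z$. By \eqref{jensen}, $\hat\nu(\frac{y\pm z}2)^p\le\E_0\|\frac{Y\pm Z}2\|_{\ell_2}^2$. Add the two inequalities and use the parallelogram law.
\end{proof}

The last lemma of this section carries the value of a pairing from the center of the disc to the boundary.

\begin{lem}\label{constant}
Let $\nu$ be a family, let $h,z\in\C^\Delta$, and let $\Phi$ be extremal for $h$ with respect to $\nu^*$. There is $Z\in H^\infty(\C^\Delta)$ with $Z(0)=z$ such that, for almost every $t$ on the circle,
\[
\nu_t(Z(t))\le3\hat\nu(z)\quad\text{and}\quad\Phi(t)(Z(t))=h(z).
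\]
\end{lem}

\begin{proof}
The case $h=0$ is trivial, so we may assume that $h$ has norm one. Choose $u$ with $\hat\nu(u)=h(u)=1$, and let $U$ and $Z_0$ be extremal for $u$ and $z$. The analytic function $\Phi(U)$ is bounded by $1$ and equals $1$ at the origin, so it is constant. The function $g=\Phi(Z_0)-h(z)$ vanishes at the origin and is bounded by $2\hat\nu(z)$. Take $Z=Z_0-gU$.
\end{proof}

\section{The definition of the space $X$.}\label{def}

We obtain $X$ as the diagonal of a larger space, in which each coordinate $i$ is repeated once for every possible list of levels. Restricting attention to high levels then becomes a coordinate projection, and projections behave well under interpolation.

\begin{ntt}
Let $\Gamma=\{(S,i):i\in\N,\ S\subset\{1,\ldots,i\}\}$ and let $V$ be the complex space $c_{00}(\Gamma)$. Elements of $V$ serve both as vectors and as functionals.
\begin{enumerate}
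\item[(i)] The \emph{position} of $(S,i)$ is $i$ and its \emph{level} is $\min S$, where $\min\varnothing=\infty$. A finite level never exceeds the position.
\item[(ii)] For a finite or infinite interval $E\subset\N$, we write $Ez$ for the restriction of $z\in V$ to positions in $E$. For $\Lambda\subset\N\cup\{\infty\}$, we write $Q_\Lambda z$ for the restriction to levels in $\Lambda$. The symbols $Q_k$, $Q_{\le s}$ and $Q_{>s}$ have the obvious meaning, and $Q_{>s}$ includes the level $\infty$.
\item[(iii)] For $k\in\N$ let $\pi_k$ be the restriction to positions $\ge k$ and levels $>k$. Put $(\partial_kz)(S,i)=z(S\cup\{k\},i)$ if $k\le i$ and $k<\min S$, and $(\partial_kz)(S,i)=0$ otherwise. Thus $\partial_k=\partial_kQ_k$, and $\partial_k$ maps $Q_kV$ onto $\pi_kV$ by relabelling the coordinates.
\item[(iv)] The \emph{bands} are the sets of levels $D_b=\{k\in\N:4^{b-1}\le k<4^b\}$, for $b\in\N$. Note that $\min D_b\ge b$.
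\item[(v)] A \emph{basic projection} is a product of projections $E$ and $Q_\Lambda$, where $\Lambda$ is an interval of $\N\cup\{\infty\}$, or a union of bands with or without the point $\infty$.
\end{enumerate}
\end{ntt}

\subsection*{Special sequences.}
A \emph{node} is a triple $\phi=(b,I,P)$, where $b\in\N$, $I$ is an interval, and $P$ is a polynomial in one variable with coefficients in $IQ_{D_b}V$. We require the coordinates of the coefficients to lie in $\mathbb Q$ if $\K=\R$, and in $\mathbb Q+i\mathbb Q$ if $\K=\C$. There are countably many nodes. Fix an injection $\sigma$ into $\N$ from the set of all tuples $(d,s,\phi_1,\ldots,\phi_l)$, with $d,s\in\N$, $l\ge0$ and nodes $\phi_i=(b_i,I_i,P_i)$, such that
\[
\sigma(d,s,\phi_1,\ldots,\phi_l)>\max\{d,s,b_1,\ldots,b_l,\max I_1,\ldots,\max I_l\}.
\]
A sequence of nodes $(\phi_l)_{l=1}^d$ is \emph{special} if $I_1<\cdots<I_d$ and there is $s\in\N$ with $b_l=\sigma(d,s,\phi_1,\ldots,\phi_{l-1})$ for $1\le l\le d$. Special sequences have the following two properties.
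\begin{itemize}
\item[(S1)] We have $d<b_1<\cdots<b_d$ and $\min D_{b_{l+1}}>\max I_l$.
\item[(S2)] If $(\phi_l)$ and $(\phi'_l)$ are special and $b_l=b'_{l'}$, then the sequences have the same length, $l=l'$, and $\phi_i=\phi'_i$ for all $i<l$.
\end{itemize}
If $c=b_l$ for some special sequence of length $d$, we say that $c$ has \emph{height} $d$ and \emph{history} $H(c)=\{b_1,\ldots,b_l\}$. This is well defined by (S2). Any other $c\in\N$ has height $1$ and history $\{c\}$. We denote by $T_d$ the union of the bands $D_c$ such that $c$ has height $d$.

\subsection*{The norms on the arc.}
Given $t\in\T_1$ and a norm $|\cdot|_t$ on $V$, define for $k\ge0$
\begin{equation}\label{R}
R_{t,k}(z)=\sup\Big\{\sum_{l=1}^n|E_lQ_{>\max E_{l-1}}z|_t:\ n\le2^k,\ E_1<\cdots<E_n\Big\},
\end{equation}
where $\max E_0=0$. Next put
\begin{equation}\label{circ}
|z|^\circ_t=\max\Big\{\|Q_\infty z\|_{\ell_\infty},\ \max_{k\ge1}R_{t,k}(\partial_kz)\Big\}.
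\end{equation}
Writing $|\cdot|_t^{\circ*}$ for the dual of this norm, set
\begin{equation}\label{Sigma}
\Sigma_t(z)=\sup\sum_{l=1}^d\frac{|P_l(t)(EQ_\Lambda z)|}{\max\{1,|P_l(t)|_t^{\circ*}\}}.
\end{equation}
The supremum is over all special sequences of all lengths $d$, all intervals $E\subset\N$ and all intervals $\Lambda\subset\N\cup\{\infty\}$.

\begin{prop}\label{exist}
There are norms $(|\cdot|_t)_{t\in\T_1}$ on $V$ with $|z|_t=\max\{|z|_t^\circ,\Sigma_t(z)\}$ and with the following properties.
\begin{itemize}
\item[(i)] The function $t\mapsto|z|_t$ is measurable and $\|z\|_{\ell_\infty}\le|z|_t^\circ\le|z|_t\le\|z\|_{\ell_1}$.
\item[(ii)] Basic projections are contractive for $|\cdot|_t$, $R_{t,k}$ and $|\cdot|_t^\circ$. Every $Q_\Lambda$ is contractive for $|\cdot|^\circ_t$.
\item[(iii)] The $l$-th term in \eqref{Sigma} is at most $|I_lQ_{D_{b_l}}z|_t^\circ$.
\item[(iv)] If $\K=\R$, then $|\bar z|_{\bar t}=|z|_t$.
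\end{itemize}
\end{prop}

\begin{proof}
Start with the norm $\|\cdot\|_{\ell_\infty}$ and repeatedly replace $|\cdot|_t$ by $\max\{|\cdot|^\circ_t,\Sigma_t\}$. This operation is monotone, since enlarging $|\cdot|_t^\circ$ decreases the denominators in \eqref{Sigma}. The first step does not decrease the norm, so we obtain an increasing sequence of norms.

Suppose that the current norm lies between the $\ell_\infty$ and $\ell_1$ norms and that basic projections are contractive for it. These projections commute with each other, and $E$ commutes with $\partial_k$, so the assertions about $R_{t,k}$ and $|\cdot|^\circ_t$ in (ii) hold. Then (iii) follows, and it gives $\Sigma_t(z)\le\|z\|_{\ell_1}$. The seminorm $\Sigma_t$ does not increase under restriction to an interval of positions or of levels, by its definition. Restriction to a union of bands leaves each term of \eqref{Sigma} unchanged or makes it zero. Hence the next norm has the same two properties. Measurability is preserved because all the suprema, including those defining the dual norms, may be taken over countable sets. Property (iv) is preserved because $P(\bar t)=\overline{P(t)}$ when $\K=\R$.

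Let $|\cdot|_t$ be the limit. The convergence is uniform on bounded subsets of finite dimensional subspaces, so each dual norm in \eqref{Sigma} decreases to the corresponding dual norm for the limit. Suprema commute with increasing limits, and therefore the equation holds.
\end{proof}

\subsection*{The space $X$.}
Only finitely many coordinates have position at most $M$. On these coordinates we interpolate the families $(|\cdot|_t)$, $(|\cdot|^\circ_t)$ and $(R_{t,k})$. By Lemma \ref{interp}(i) the results are consistent as $M$ varies. They define norms on $V$, which we denote by
\[
\|\cdot\|,\qquad\|\cdot\|^\circ\qquad\text{and}\qquad\rho_k\quad(k\ge0)
\]
respectively. Basic projections are contractive for all of them, and $\rho_0=\|\cdot\|$.

Let $w_0=(2^\delta-1)/2<1$ and $w_k=w_02^{-\delta k}$, so that $\sum_{k\ge1}w_k=1/2$. Define
\[
J:c_{00}(\N;\K)\to V,\qquad (Jx)(S,i)=x_i\prod_{k\in S}w_k .
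\]
Then $J$ commutes with interval projections and $\partial_kJ=w_k\pi_kJ$. The space $X$ is the completion of $c_{00}(\N;\K)$ under $\|x\|=\|Jx\|$. The unit vectors form a bimonotone basis of $X$. For $x\in c_{00}$ we write
\[
\|x\|_k=\|Q_kJx\|\qquad\text{and}\qquad\|x\|_{>s}=\|Q_{>s}Jx\|.
\]

\begin{rem}\label{real}
Let $\K=\R$. By Proposition \ref{exist}(iv), the map which sends $Z(\zeta)$ to $\overline{Z(\bar\zeta)}$ preserves the boundary bounds of vectors and of functionals. Hence $\|\bar z\|=\|z\|$, and a real functional has the same norm on the real part of $V$ as on $V$. Averaging an extremal function with its reflection shows that a real functional has an extremal function with real Taylor coefficients.
\end{rem}

\begin{prop}\label{uc}
Both $X$ and $X^*$ have modulus of convexity at least $1-(1-(\ee/2)^p)^{1/p}$. In particular $X$ is reflexive.
\end{prop}

\begin{proof}
For $X$ this is Lemma \ref{interp}(iv). Hence $X$ is reflexive and the finitely supported functionals are dense in $X^*$. By the Hahn--Banach theorem, each of them equals $h\circ J$ for some $h\in V$ of the same dual norm. Now apply Lemma \ref{interp}(iv) to the dual family.
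\end{proof}

\section{Basic norm evaluations on block sequences of $X$.}\label{basic}

The estimates of this section hold without passing to subsequences. We first describe how the norm of $V$ splits over the levels. We say that $z\in V$ is \emph{$m$-low} if it is supported on levels $\le m$ and positions $\ge m$.

\begin{lem}\label{split}
Let $z\in V$.
\begin{itemize}
\item[(i)] If $z$ is $m$-low, or is supported on a single band or a single level, then $|z|_t=|z|_t^\circ$ for $t\in\T_1$, and $\|z\|=\|z\|^\circ$.
\item[(ii)] We have $(\|z\|^\circ)^p=\sum_{k\le\infty}\|Q_kz\|^p\le\|z\|^p$, and $\|Q_kz\|=\rho_k(\partial_kz)$ for $k\in\N$.
\item[(iii)] We have $\|Q_\N z\|^p=\sum_d\|Q_{T_d}z\|^p$. If $z$ is supported on levels in $T_1\cup\cdots\cup T_d$, then $\|z\|\le d\|z\|^\circ$.
\end{itemize}
\end{lem}

\begin{proof}
(i) At most one term of any sum in \eqref{Sigma} is nonzero. For $m$-low vectors this follows from (S1): a nonzero $l$-th term forces $\max I_l\ge m$, and then all later bands lie above $m$. Apply Proposition \ref{exist}(iii) and then Lemma \ref{interp}(ii) with $N=1$.

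(ii) Since $|z|_t^\circ=\max_k|Q_kz|_t^\circ$, the first formula follows from (i) and Lemma \ref{interp}(i),(ii). The relabelling $\partial_k$ carries the family $(|\cdot|_t)$ on $Q_kV$ to the family $(R_{t,k})$ on $\pi_kV$, which gives the second formula.

(iii) A special sequence of length $d$ uses only bands contained in $T_d$. Hence $|Q_\N z|_t=\max_d|Q_{T_d}z|_t$, and $|z|_t\le d|z|_t^\circ$ under the stated assumption. Apply Lemma \ref{interp}(i),(ii).
\end{proof}

In particular, for $x\in c_{00}$ and $k\in\N$,
\begin{equation}\label{level}
\|x\|_k=w_k\,\rho_k(\pi_kJx).
\end{equation}
The next lemma compares the levels $k$ and $k+j$ in both directions.

\begin{lem}\label{rho}
Let $k,j\ge0$ and $N=2^j$, and let $E_1<\cdots<E_N$ be intervals.
\begin{itemize}
\item[(i)] We have $\rho_k(y)\le2^{\theta k}\|y\|$ for all $y\in V$, and $\rho_k(y)\le\|y\|$ if $y$ is $m$-low for some $m$.
\item[(ii)] If $y_a=E_ay_a$, then $\rho_{k+j}(\sum_ay_a)\le(3N)^\theta(\sum_a\rho_k(y_a)^p)^{1/p}$.
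\item[(iii)] If $s_1\ge0$ and $s_a\ge\max E_{a-1}$ for $a\ge2$, then for all $y\in V$,
\[
\sum_{a=1}^N\rho_k(E_aQ_{>s_a}y)\le N^{1/p}\rho_{k+j}(y).
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Clearly $R_{t,k}\le2^k|\cdot|_t$. If $y$ is $m$-low and the $l$-th term of a sum in \eqref{R} is nonzero, then $\max E_l\ge m$ and all later terms vanish. So $R_{t,k}(y)\le|y|_t$. Apply Lemma \ref{interp}(ii) with $N=1$.

(ii) Consider a sum in \eqref{R} for $R_{t,k+j}(\sum_ay_a)$, formed with intervals $F_1<\cdots<F_n$. Let $G_a=\{l:F_l\cap E_a\ne\varnothing\}$, so that $\sum_a\#G_a\le2^{k+j}+N$. Divide each $G_a$ into $\lceil2^{-k}\#G_a\rceil$ consecutive groups of at most $2^k$ elements. There are at most $3N$ groups in all. The terms belonging to one group of $G_a$, evaluated at $y_a$, add up to at most $R_{t,k}(y_a)$. Thus $R_{t,k+j}(\sum_ay_a)\le3N\max_aR_{t,k}(y_a)$, and Lemma \ref{interp}(ii) applies.

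(iii) In computing $R_{t,k}(E_aQ_{>s_a}y)$ we may use only intervals contained in $E_a$, since intersecting with $E_a$ can only lower the thresholds. Concatenate $N$ such systems of intervals. The threshold for the first interval of the $a$-th system becomes at most $s_a$. Hence $\sum_aR_{t,k}(E_aQ_{>s_a}y)\le R_{t,k+j}(y)$, and Lemma \ref{interp}(iii) applies.
\end{proof}

The constraints enter through the following lemma. It says that a vector supported far out is essentially determined by its high levels.

\begin{lem}\label{first}
Let $x\in c_{00}$ be supported in $[m,\infty)$. For $1\le k\le m$,
\begin{equation}\label{first1}
\|x\|_k\le w_k\|x\|+w_k\rho_k(Q_{>m}Jx).
\end{equation}
Moreover,
\begin{equation}\label{first2}
\|x\|\le2\|x\|_{>m}+2\Big(\sum_{k=1}^mw_k^p\,\rho_k(Q_{>m}Jx)^p\Big)^{1/p}.
\end{equation}
\end{lem}

\begin{proof}
The vector $Q_{\le m}Jx$ is $m$-low, so \eqref{first1} follows from \eqref{level} and Lemma \ref{rho}(i). By Lemma \ref{split},
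\begin{equation}\label{first3}
\|x\|\le\|x\|_{>m}+\Big(\sum_{k=1}^m\|x\|_k^p\Big)^{1/p}.
\end{equation}
Insert \eqref{first1} and use $\sum_{k\ge1}w_k=1/2$ to obtain \eqref{first2}.
\end{proof}

\begin{prop}\label{upper}
Let $1\le j\le m$ and $N=2^j$. Let $x_1,\ldots,x_N$ be a block sequence in the unit ball of $X$, supported in $[m,\infty)$, and put $v=N^{-1/2}\sum_ax_a$. If $\|v\|_{>m}\le KN^{-\delta}$, then:
\begin{itemize}
\item[(i)] $\|v\|_k\le w_k\|v\|+K2^{-\delta(j-k)}$ for $1\le k\le j$;
\item[(ii)] $\|v\|_{k+j}^p\le3^pN^{-1}\sum_a\|x_a\|_k^p$ for $k\ge1$;
\item[(iii)] $\|v\|\le C_0(K+1)$, where $C_0=6+2/(1-2^{-\delta})$.
\end{itemize}
\end{prop}

\begin{proof}
Part (i) follows from \eqref{first1} and Lemma \ref{rho}(i), because $w_k2^{\theta k}\le2^{\delta k}$. For (ii), use \eqref{level}, Lemma \ref{rho}(ii) and $\pi_{k+j}=\pi_{k+j}\pi_k$ to get
\[
\|v\|_{k+j}\le w_kN^{-\delta-1/2}(3N)^\theta\Big(\sum_a\rho_k(\pi_kJx_a)^p\Big)^{1/p}
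=3^\theta N^{-1/p}\Big(\sum_a\|x_a\|_k^p\Big)^{1/p}.
\]
Since $\sum_k\|x_a\|_k^p\le1$, part (ii) gives $\sum_{k>j}\|v\|_k^p\le3^p$. Together with (i) and \eqref{first3} this yields
\[
\|v\|\le K+\frac12\|v\|+\frac K{1-2^{-\delta}}+3,
\]
which proves (iii).
\end{proof}

\section{Averages and spreading models in $X$ and $X^*$.}\label{averages}

We now show that an average of $2^j$ far apart terms of a block sequence is concentrated on levels comparable to $j$. We do this first in $X$ and then in $X^*$. The first lemma verifies the hypothesis of Proposition \ref{upper}. Its point is that, on high levels, a special sequence can act on only one of the chosen terms.

\begin{lem}\label{generic}
Every block sequence in the unit ball of $X$ has a subsequence $(x_n)$ with the following property. For each $N\in\N$ there are arbitrarily large $m$ such that, for almost all $N$-tuples,
\[
\Big\|\sum_{i=1}^Nx_{n_i}\Big\|_{>m}\le2N^{1/p}.
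\]
\end{lem}

\begin{proof}
Let $(x_n)$ be a block sequence on $(E_n)$ and put $z_n=Jx_n$. For $a\le a'$ let $\Lambda(a,a')$ be the union of the bands $D_c$ with $H(c)\cap[a,a']\ne\varnothing$. Every such $c$ satisfies $c\ge a$ and, by (S1), has height at most $a'$. Pass to a subsequence for which all the limits
\[
\alpha_d=\lim_n\|Q_{T_d}z_n\|^p\qquad\text{and}\qquad\gamma(a,a')=\lim_n\|Q_{\Lambda(a,a')}z_n\|
\]
exist. By Lemma \ref{split}(iii), $\sum_d\alpha_d\le1$.

We claim that for every $\eta>0$ there are arbitrarily large $a$ such that $\gamma(a,a')<\eta$ for all $a'\ge a$. If not, there are infinitely many disjoint intervals $[a_i,a_i']$ with $\gamma(a_i,a_i')\ge\eta$. Choose $d_0$ with $\sum_{d>d_0}\alpha_d<(\eta/2)^p$. Write $\Lambda(a_i,a_i')=\Lambda_i\cup\Lambda_i'$, where $\Lambda_i$ consists of the bands whose index has height at most $d_0$ and $\Lambda'_i$ of the others. By Lemma \ref{split}(iii),
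\[
\limsup_n\|Q_{\Lambda_i'}z_n\|^p\le\sum_{d_0<d\le a_i'}\alpha_d<(\eta/2)^p,
\]
and therefore $\liminf_n\|Q_{\Lambda_i}z_n\|^\circ\ge\eta/(2d_0)$ for each $i$. On the other hand, the history of an index of height at most $d_0$ has at most $d_0$ elements. So each level belongs to at most $d_0$ of the sets $\Lambda_i$, and Lemma \ref{split}(ii) gives $\sum_i(\|Q_{\Lambda_i}z_n\|^\circ)^p\le d_0$ for every $n$. This contradicts Fatou's lemma and proves the claim.

Take $a$ as in the claim for $\eta=1/N$, and let $m=4^{a-1}-1$. Given an $N$-tuple, put $M_1=a$ and $M_{i+1}=\max\{a,\max E_{n_i}\}$. For almost all $N$-tuples we have
\begin{equation}\label{bad}
\|Q_{\Lambda(a,M_i)}z_{n_i}\|<1/N\qquad(1\le i\le N).
\end{equation}
Let $\Delta_i$ be the set of coordinates with position in $E_{n_i}$ and with level larger than $m$ but not in $\Lambda(a,M_i)$. The projection onto $\Delta_i$ is basic. If $\Delta_i$ has a coordinate with level in $D_c$, then
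\[
H(c)\cap[a,M_i]=\varnothing\qquad\text{and}\qquad M_i<c\le\max E_{n_i}\le M_{i+1}.
\]
Thus different sets $\Delta_i$ use different bands. Moreover, no special sequence contains a band $D_c$ used by $\Delta_i$ and a band $D_{c'}$ used by $\Delta_{i'}$ with $i<i'$, since then $c\in H(c')\cap[a,M_{i'}]$. It follows from \eqref{circ} and \eqref{Sigma} that $|\sum_iy_i|_t\le\max_i|y_i|_t$ whenever $y_i$ is supported on $\Delta_i$.

Apply Lemma \ref{interp}(ii) to the vectors $y_i=Q_{>m}z_{n_i}-Q_{\Lambda(a,M_i)}z_{n_i}$. We get $\|\sum_iy_i\|\le N^{1/p}$, and \eqref{bad} completes the proof.
\end{proof}

\begin{prop}\label{vectors}
Let $C_1=3C_0$. Every block sequence in the unit ball of $X$ has a subsequence $(x_n)$ for which the averages $v=N^{-1/2}\sum_{a=1}^Nx_{n_a}$, where $N=2^j$, satisfy the following.
\begin{itemize}
\item[(i)] For every $j\ge1$ and almost all $N$-tuples, $\|v\|\le C_1$.
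\item[(ii)] Given $\ee>0$, for all sufficiently large $s$, all $j>2s$ and almost all $N$-tuples,
\[
\|Q_{>s}Jv-Q_{[j/2,2j)}Jv\|\le\ee.
\]
\end{itemize}
\end{prop}

\begin{proof}
Pass to a subsequence as in Lemma \ref{generic} for which $\mu_k=\lim_n\|x_n\|_k^p$ exists for all $k$. Then $\sum_k\mu_k\le1$. Given $j$, take $m\ge2j$ from Lemma \ref{generic}. For almost all $N$-tuples, $v$ is supported in $[m,\infty)$ and $\|v\|_{>m}\le2N^{-\delta}$. So Proposition \ref{upper} applies with $K=2$, and this gives (i).

For (ii), write $Q_{>s}-Q_{[j/2,2j)}=Q_{(s,j/2)}+Q_{[2j,m]}+Q_{>m}$. Proposition \ref{upper}(i) gives
\[
\|Q_{(s,j/2)}Jv\|\le C_1\sum_{k>s}w_k+\frac{2\cdot2^{-\delta j/2}}{1-2^{-\delta}}.
\]
The vector $Q_{[2j,m]}Jv$ is $m$-low. By Lemma \ref{split} and Proposition \ref{upper}(ii), for almost all $N$-tuples,
\[
\|Q_{[2j,m]}Jv\|^p\le\frac{3^p}N\sum_{a=1}^N\sum_{k=j}^m\|x_{n_a}\|_k^p\le3^p\Big(2^{-j}+\sum_{k\ge j}\mu_k\Big).
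\]
Finally $\|Q_{>m}Jv\|\le2\cdot2^{-\delta j}$. All three bounds tend to zero as $s\to\infty$, uniformly for $j>2s$.
\end{proof}

The next proposition is the counterpart for functionals, and it is what gives access to quotients. It is essential that the constant $C_2$ does not depend on $j$ or $\ee$.

\begin{prop}\label{functionals}
Let $C_2=2+4/w_0$. Every block sequence in the unit ball of $X^*$ has a subsequence $(f_n)$ with the following property. Given $\ee>0$, for all sufficiently large $j$ and almost all $N$-tuples, where $N=2^j$, the functional $\varphi=N^{-1/2}\sum_{a=1}^Nf_{n_a}$ satisfies
\begin{equation}\label{dual}
|\varphi(x)|\le C_2\|Q_{[j,2j)}Jx\|+\ee\|x\|\qquad(x\in c_{00}).
\end{equation}
\end{prop}

\begin{proof}
Let $(f_n)$ be a block sequence on $(E_n)$, and put $m_n=\min E_n$. For $1\le k\le m_n$ define the seminorm
\[
\tau_{n,k}(x)=w_k\,\rho_k(E_nQ_{>m_n}Jx).
\]
By \eqref{level}, $\tau_{n,k}(x)\le\|E_nx\|_k$. Applying \eqref{first2} to $E_nx$ gives
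\[
|f_n(x)|\le2\|E_nx\|_{>m_n}+2\Big(\sum_{k=1}^{m_n}\tau_{n,k}(x)^p\Big)^{1/p}.
\]
The right-hand side is the restriction to the diagonal of a seminorm on a direct sum of copies of $c_{00}$. Extending $f_n$ from the diagonal by the Hahn--Banach theorem, we find $\la_{n,k}\ge0$ with $\sum_k\la_{n,k}^{p'}\le1$ and
\begin{equation}\label{dual1}
|f_n(x)|\le2\|E_nx\|_{>m_n}+2\sum_{k=1}^{m_n}\la_{n,k}\tau_{n,k}(x)\qquad(x\in c_{00}).
\end{equation}
Pass to a subsequence for which $\la_k=\lim_n\la_{n,k}$ exists for all $k$. Then $\sum_k\la_k^{p'}\le1$.

Put $\eta=\ee/6$ and let $j$ be so large that $(\sum_{k\ge j}\la_k^{p'})^{1/p'}<\eta$. Choose $m\ge j$ with $(\sum_{k>m}\la_k^{p'})^{1/p'}<\eta/N$. Given an $N$-tuple, let $s_1=m+j$ and $s_a=\max\{m+j,\max E_{n_{a-1}}\}$ for $a\ge2$. For almost all $N$-tuples we have
\[
m_{n_a}\ge s_a\qquad\text{and}\qquad\sum_{k\le s_a}|\la_{n_a,k}-\la_k|<\eta/N\qquad(1\le a\le N).
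\]
Split the sum in \eqref{dual1} into the ranges $k\le m$, $m<k\le s_a$ and $k>s_a$. By H\"older's inequality and Lemma \ref{split}(ii), the sum over the last range is at most $\|E_{n_a}x\|_{>s_a}$. In the first two ranges we replace $\la_{n_a,k}$ by $\la_k$, and in the second we then use the choice of $m$. This gives
\begin{equation}\label{dual2}
|f_{n_a}(x)|\le4\|E_{n_a}x\|_{>s_a}+2\sum_{k=1}^m\la_k\tau_{n_a,k}(x)+\frac{4\eta}N\|x\|.
\end{equation}

Let $0\le k\le m$. Since $m_{n_a}\ge s_a\ge k+j$, we have $E_{n_a}Q_{>s_a}=E_{n_a}Q_{>s_a}\pi_{k+j}$. Lemma \ref{rho}(iii) and \eqref{level} therefore yield
\[
\sum_{a=1}^Nw_k\,\rho_k(E_{n_a}Q_{>s_a}Jx)\le w_kN^{1/p}\rho_{k+j}(\pi_{k+j}Jx)=N^{1/2}\|x\|_{k+j}.
\]
For $k=0$ the left-hand side is $w_0\sum_a\|E_{n_a}x\|_{>s_a}$, and for $k\ge1$ it is at least $\sum_a\tau_{n_a,k}(x)$. Summing \eqref{dual2} over $a$ we obtain
\[
|\varphi(x)|\le\frac4{w_0}\|x\|_j+2\sum_{k=1}^m\la_k\|x\|_{k+j}+4\eta\|x\|.
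\]
By H\"older's inequality, the terms of the middle sum with $k<j$ contribute at most $2\|Q_{[j,2j)}Jx\|$, and those with $k\ge j$ at most $2\eta\|x\|$. This proves \eqref{dual}.
\end{proof}

\begin{rem}\label{hump}
Let $(x_n)$ and $(f_n)$ be weakly null in $X$ and $X^*$. As $X$ is reflexive, the biorthogonal functionals form a basis of $X^*$. So, after passing to a common subsequence, there are intervals $E_1<E_2<\cdots$ with
\[
\sum_n\big(\|x_n-E_nx_n\|+\|f_n-E_nf_n\|\big)\le1.
\]
\end{rem}

\begin{cor}\label{sm}
There is a constant $C$ such that every spreading model $(\tilde u_i)$ generated by a normalized weakly null sequence in a quotient of $X$ satisfies
\[
C^{-1}\sqrt N\le\Big\|\sum_{i=1}^N\tilde u_i\Big\|\le C\sqrt N\qquad\text{for all large }N.
\]
\end{cor}

\begin{proof}
Let $(u_n)\subset X/Z$ generate $(\tilde u_i)$. Choose norm one liftings of the $u_n$ and norming functionals in $Z^\perp$. Pass to a subsequence, subtract the weak limits and divide by $2$. We obtain weakly null sequences $(x_n)$ and $(f_n)$ in the unit balls of $X$ and $Z^\perp$, such that $x_n$ lifts $u_n/2$ and $f_n(u_n)\to1/2$. By Remark \ref{hump} and Propositions \ref{vectors} and \ref{functionals}, after passing to a further subsequence we have, for large $N=2^j$ and almost all $N$-tuples,
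\[
\Big\|\sum_ax_{n_a}\Big\|\le C_1\sqrt N+1,\qquad\Big\|\sum_af_{n_a}\Big\|\le(C_2+1)\sqrt N+1.
\]
By weak nullity we also have $|(\sum_af_{n_a})(\sum_au_{n_a})|\ge N/4$. This proves the estimates for powers of two. The general case follows because $(\tilde u_i)$ is $1$-suppression unconditional.
\end{proof}

\section{Special sequences of averages in $X$ and $X^*$.}\label{special}

In this section we choose the lengths of successive averages according to $\sigma$. The averages of the functionals then form a special sequence, so their sum is small. That sequence nearly annihilates the averages of the vectors, so their sum is no larger than the estimates of Section \ref{basic} allow.

\begin{prop}\label{key}
There is a constant $C_3$ with the following property. Let $(x_n)$ and $(f_n)$ be block sequences on the same intervals $(E_n)$, in the unit balls of $X$ and $X^*$, with $f_n(x_n)\to0$. Then for every $d=2^r$, $r\in\N$, there is a finitely supported sequence $(a_n)\subset[0,1]$ such that
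\[
\sum_na_n^2=d,\qquad\Big\|\sum_na_nx_n\Big\|\le C_3d^{1/2},\qquad\Big\|\sum_na_nf_n\Big\|\le C_3d^{1/p}.
\]
\end{prop}

\begin{proof}
Put $\ee=1/d$. Pass to a subsequence which satisfies the conclusions of Propositions \ref{vectors} and \ref{functionals} and has $|f_n(x_n)|\le\ee$ for all $n$. Fix $s\ge r$ so large that both propositions apply, with this $\ee$, to every $j>2s$.

\smallskip
\noindent\emph{Step 1: The choice of the special sequence.}
Suppose that $1\le l\le d$ and that the nodes $\phi_1,\ldots,\phi_{l-1}$ have been chosen. Put
\[
b_l=\sigma(d,s,\phi_1,\ldots,\phi_{l-1}),\qquad j_l=2\cdot4^{b_l-1},\qquad N_l=2^{j_l}.
\]
Then $j_l>2s$, and $D_{b_l}$ is the set of levels in $[j_l/2,2j_l)$. Choose a set $F_l\subset\N$ with $N_l$ elements for which
\[
v_l=N_l^{-1/2}\sum_{n\in F_l}x_n\qquad\text{and}\qquad\varphi_l=N_l^{-1/2}\sum_{n\in F_l}f_n
\]
satisfy the conclusions of the two propositions. Let $I_l$ be the smallest interval containing $E_n$ for all $n\in F_l$. We take $F_l$ so far out that $\min I_l\ge s$ and, if $l>1$, $I_l>I_{l-1}$. With $z_l=Q_{D_{b_l}}Jv_l$ we have
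\begin{equation}\label{zl}
\|z_l\|\le\|v_l\|\le C_1\qquad\text{and}\qquad\|Q_{>s}Jv_l-z_l\|\le\ee.
\end{equation}

Let $\Delta_l$ be the set of coordinates with level in $D_{b_l}$ and position in $I_l$. By \eqref{dual} and the Hahn--Banach theorem, $\varphi_l$ is the sum of a functional dominated by $C_2\|Q_{D_{b_l}}Jx\|$ and a functional of norm at most $\ee$. Extend the first of these from $Q_{D_{b_l}}J(c_{00})$ to $V$ and restrict it to $\Delta_l$. As $\varphi_l=I_l\varphi_l$, we obtain $h_l\in V$, supported on $\Delta_l$, with
\begin{equation}\label{hl}
\|h_l\|^*\le C_2\qquad\text{and}\qquad\|\varphi_l-h_l\circ J\|\le\ee.
\end{equation}
If $\K=\R$, then $h_l$ is real (see Remark \ref{real}). Since $\varphi_l(v_l)=N_l^{-1}\sum_{n\in F_l}f_n(x_n)$, we have
\[
|h_l(z_l)|=|h_l(Jv_l)|\le\ee+C_1\ee\le2C_1\ee.
\]

On $\Delta_l$ the norms $|\cdot|_t$ and $|\cdot|_t^\circ$ agree, by Lemma \ref{split}(i). Let $\Phi_l$ be an extremal function for $h_l/C_2$ supported on $\Delta_l$, with real Taylor coefficients if $\K=\R$. Apply Lemma \ref{constant} on $\C^{\Delta_l}$ to get $Z_l$, supported on $\Delta_l$, with $Z_l(0)=z_l$. For almost every $t\in\T_1$,
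\begin{equation}\label{bounds}
|\Phi_l(t)|_t^{\circ*}\le1,\qquad|Z_l(t)|_t^\circ\le3C_1,\qquad|\Phi_l(t)(Z_l(t))|\le2C_1\ee,
\end{equation}
and on $\T_0$ we have $\|\Phi_l(t)\|_{\ell_2}\le1$ and $\|Z_l(t)\|_{\ell_2}\le3C_1$.

The Fej\'er means of $\Phi_l$ converge to $\Phi_l$ in $L_1$. Perturbing the coefficients of one of them, we find a node $\phi_l=(b_l,I_l,P_l)$ such that
\[
e_l(t)=|P_l(t)-\Phi_l(t)|_t^{\circ*}\qquad\text{satisfies}\qquad\E_1e_l\le\ee.
\]
This completes the induction, and $(\phi_l)_{l=1}^d$ is special. Put $e=\sum_le_l$, so that $\E_1e\le1$. Define $a_n=N_l^{-1/2}$ for $n\in F_l$, and $a_n=0$ for all other $n$. Then $\sum_na_n^2=d$, $\sum_na_nx_n=\sum_lv_l$ and $\sum_na_nf_n=\sum_l\varphi_l$.

\smallskip
\noindent\emph{Step 2: The sum of the functionals.}
Let $\Phi=\sum_l\Phi_l$. For almost every $t\in\T_1$ we have $|P_l(t)|_t^{\circ*}\le1+e(t)$ for all $l$. Using the special sequence $(\phi_l)$ in \eqref{Sigma}, we get for $y\in V$
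\[
|\Phi(t)(y)|\le\sum_l|P_l(t)(y)|+e(t)|y|_t\le(1+e(t))\Sigma_t(y)+e(t)|y|_t\le(1+2e(t))|y|_t.
\]
On $\T_0$ we have $\|\Phi(t)\|_{\ell_2}^2\le d$, since the sets $\Delta_l$ are disjoint. Theorem \ref{ccrsw} and \eqref{jensen}, applied to the dual family, give $\|\Phi(0)\|^*\le3d^{1/p}$. As $\sum_lh_l=C_2\Phi(0)$, it follows from \eqref{hl} that
\[
\Big\|\sum_l\varphi_l\Big\|\le3C_2d^{1/p}+1.
\]

\smallskip
\noindent\emph{Step 3: The sum of the vectors.}
Let $Z=\sum_lZ_l$ and fix $t\in\T_1$ for which \eqref{bounds} holds for all $l$. The bands $D_{b_l}$ are distinct, so $|Z(t)|_t^\circ\le3C_1$.

To estimate $\Sigma_t(Z(t))$, consider a sum in \eqref{Sigma} formed with a special sequence $(\phi'_i)$ and intervals $E$ and $\Lambda$. Each of its terms is at most $3C_1$, by Proposition \ref{exist}(iii). The $i$-th term vanishes unless $b_i'=b_l$ for some $l$. In that case (S2) gives $i=l$ and $\phi'_{i'}=\phi_{i'}$ for all $i'<l$. Hence every nonzero term, except possibly the last one, comes from one of our own nodes $\phi_l$.

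There are at most four indices $l$ for which $I_l$ meets both $E$ and its complement, or $D_{b_l}$ meets both $\Lambda$ and its complement. For any other $l$, the term coming from $\phi_l$ is either zero or at most
\[
|P_l(t)(Z_l(t))|\le2C_1\ee+3C_1e_l(t).
\]
Consequently $|Z(t)|_t\le15C_1+2C_1+3C_1e(t)$, and so $\E_1|Z(t)|_t\le20C_1$. On $\T_0$ we have $\|Z(t)\|_{\ell_2}^2\le9C_1^2d$. By \eqref{jensen}, $\|\sum_lz_l\|\le20C_1d^{1/p}$, and then \eqref{zl} gives
\[
\Big\|\sum_lv_l\Big\|_{>s}\le21C_1d^{1/p}.
\]
Finally, apply Proposition \ref{upper}(iii) to the vectors $v_l/C_1$, with $j=r$, $m=s$ and $K=21$. We obtain $\|\sum_lv_l\|\le22C_0C_1d^{1/2}$, which completes the proof.
\end{proof}

\section{Operators from subspaces to quotients of $X$.}\label{operators}

An operator $Y\to X/Z$ defines a bounded bilinear form on $Y\times Z^\perp$. We show that on weakly null sequences every such form behaves like a multiple of the duality, and we deduce the main theorem.

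\begin{lem}\label{form}
Let $Y\subset X$ and $W\subset X^*$ be subspaces, and let $\beta$ be a bounded bilinear form on $Y\times W$. There is $\la\in\K$ such that
\[
\beta(x_n,f_n)-\la f_n(x_n)\to0
\]
for all weakly null sequences $(x_n)\subset Y$ and $(f_n)\subset W$.
\end{lem}

\begin{proof}
All sequences below are weakly null sequences in $Y$ or in $W$. We first show that
\begin{equation}\label{zero}
f_n(x_n)\to0\quad\text{implies}\quad\beta(x_n,f_n)\to0.
\end{equation}
Suppose not. After passing to a subsequence and rescaling, we may assume that the $x_n$ and $f_n$ lie in the unit balls and that $|\beta(x_n,f_n)-1|\le1/2$ for all $n$. By weak nullity, a further subsequence satisfies $\sum_{n\ne n'}|\beta(x_n,f_{n'})|\le1$ and the conclusion of Remark \ref{hump}. Apply Proposition \ref{key} to $(E_nx_n)$ and $(E_nf_n)$. For every power of two $d$ we get coefficients $(a_n)\subset[0,1]$ with
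\[
\frac d2-1\le\Big|\beta\Big(\sum_na_nx_n,\sum_na_nf_n\Big)\Big|\le\|\beta\|\,(C_3d^{1/2}+1)(C_3d^{1/p}+1).
\]
This is impossible for large $d$, because $1/2+1/p<1$. So \eqref{zero} holds.

If $f_n(x_n)\to0$ for every pair of sequences, take $\la=0$. Otherwise there are $(y_n)\subset Y$, $(g_n)\subset W$ and $\la\in\K$ with $g_n(y_n)\to1$ and $\beta(y_n,g_n)\to\la$. It suffices to prove that $b=\la a$ whenever $f_n(x_n)\to a$ and $\beta(x_n,f_n)\to b$. Choose $k_n\to\infty$ so fast that
\[
g_{k_n}(x_n),\quad f_n(y_{k_n}),\quad\beta(x_n,g_{k_n}),\quad\beta(y_{k_n},f_n)
\]
all tend to zero. Then $(f_n-ag_{k_n})(x_n+y_{k_n})\to0$, while $\beta(x_n+y_{k_n},f_n-ag_{k_n})\to b-\la a$. By \eqref{zero}, $b=\la a$.
\end{proof}

\begin{thm}\label{main}
Let $Y$ and $Z$ be subspaces of $X$, and let $q:X\to X/Z$ be the quotient map. For every operator $T:Y\to X/Z$ there is $\la\in\K$ such that $T-\la q|_Y$ is compact. The same statement holds for $X^*$.
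\end{thm}

\begin{proof}
Identify $(X/Z)^*$ with $Z^\perp$. Let $\la$ be given by Lemma \ref{form} for the form $\beta(x,f)=f(Tx)$ on $Y\times Z^\perp$, and put $K=T-\la q|_Y$. Then $f_n(Kx_n)\to0$ for all weakly null sequences $(x_n)\subset Y$ and $(f_n)\subset Z^\perp$.

Suppose that $K$ is not compact. As $Y$ is reflexive, there is a weakly null sequence $(x_n)\subset Y$ with $\inf_n\|Kx_n\|>0$. Choose norm one functionals $g_n\in Z^\perp$ with $g_n(Kx_n)=\|Kx_n\|$, and pass to a subsequence which converges weakly to some $g$. Then $f_n=g_n-g$ is weakly null and $g(Kx_n)\to0$. So $f_n(Kx_n)$ does not tend to zero, which is a contradiction.

By reflexivity, an operator from a subspace of $X^*$ to a quotient of $X^*$ has the form $T^*:Z^\perp\to X^*/Y^\perp$ for some operator $T:Y\to X/Z$. The adjoint of $q|_Y$ is the canonical map $Z^\perp\to X^*/Y^\perp$. The statement for $X^*$ now follows from Schauder's theorem.
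\end{proof}

\begin{cor}\label{qs}
Every operator on a quotient of a subspace of $X$ or of $X^*$ is a scalar multiple of the identity plus a compact operator.
\end{cor}

\begin{proof}
Let $Z\subset Y$ be subspaces of $X$ or of $X^*$, and let $S$ be an operator on $Y/Z$. By Theorem \ref{main}, applied to $Sq|_Y$, there is $\la$ such that $(S-\la I)q|_Y$ is compact. Since $q$ maps the open unit ball of $Y$ onto that of $Y/Z$, the operator $S-\la I$ is compact.
\end{proof}

Theorem \ref{main}, Corollary \ref{qs} and Proposition \ref{uc} together prove the theorem stated in the introduction. We close with three questions that the construction leaves open.

\begin{problem}
Can a space with the property of Theorem \ref{main} have type $2$? Can it be a weak Hilbert space?
\end{problem}

\begin{problem}
Is there such a space in which every spreading model of a normalized weakly null sequence is equivalent to the unit vector basis of $\ell_2$?
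\end{problem}

\begin{problem}
Which subsets of $[1,\infty]$ occur as stabilized Krivine sets of spaces with the property of Theorem \ref{main}? In particular, can this set be disconnected, as it is for the spaces of \cite{BFM}?
\end{problem}

\end{document}
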